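\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}[thm]{Setting}
\newtheorem{con}[thm]{Construction}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\Hb}{\mathrm H_{\mathrm b}}
\newcommand{\Hc}{\mathrm H_{\mathrm c}}
\newcommand{\HH}{\mathrm H}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm O}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ap}{\mathsf A}
\newcommand{\bA}{\mathbf A}
\newcommand{\bM}{\mathbf M}
\newcommand{\cK}{\mathcal K}
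\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The optimal stability range for bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that restriction from $\GL_n$ to $\GL_{n-1}$ over $\R$, $\C$ or $\mathbb H$ is injective on continuous bounded cohomology up to degree $2n-2$, and bijective below that degree. Over $\C$ injectivity fails in degree $2n-1$ for every $n\geq2$. The same range holds for the symplectic, orthogonal and unitary groups. On the way we show that the continuous bounded cohomology of $\GL_n$ is finite-dimensional in every degree.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Hb^\bullet$ and $\Hc^\bullet$ for continuous bounded cohomology and continuous cohomology, both with trivial real coefficients. A chain $G_0<G_1<\cdots$ of locally compact groups is \emph{bc-stable}, with \emph{stability range} $r:\N\to\N$, if the restriction $\Hb^q(G_{s+1})\to\Hb^q(G_s)$ is bijective whenever $s\geq r(q)$.

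Monod \cite{Mon04} proved bc-stability for real and complex general linear groups. De la Cruz Mengual and Hartnick extended his argument to a general criterion modelled on Quillen's \cite[Theorem 4.6]{DH1}. It yields $r(q)=2q-2$ for general linear groups and $q\geq3$, and an exponential range for symplectic, orthogonal and unitary groups \cite{DH2}. Kastenholz and Sroka \cite{KS} obtained a range $2q+O(1)$ for $\Sp_{2r}(\R)$ and $\OO(r,r)$. Sharper results are known in degrees three and four \cite{DM,Blatz}.

The continuous cohomology of these groups is already stable from rank about $q/2$ on. Monod's conjecture that $\Hb^\bullet\to\Hc^\bullet$ is an isomorphism for semisimple groups would carry this range over to bounded cohomology. Kupers, Rudenko and Sierra have shown that this map is surjective \cite{KRS1}, but that it is not injective for $\SL_3(\C)$ \cite{KRS2}. In this article we prove that the predicted range holds nevertheless.

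\subsection{The case of general linear groups}
Throughout, $\K\in\{\R,\C,\mathbb H\}$.

\begin{thmx}\label{A}
For $n\geq1$, the restriction
\[
\Hb^q(\GL_n(\K))\longrightarrow\Hb^q(\GL_{n-1}(\K))
\]
is injective for $q\leq 2n-2$ and bijective for $q\leq2n-3$. It is not injective for $q=2n-1$ if $\K=\C$ and $n\geq2$, or if $\K=\R$ and $n\geq3$ is odd.
\end{thmx}

Thus $r(q)=\lfloor q/2\rfloor+1$ is a stability range. Over $\C$ it is the least possible value for every odd $q\geq3$. The groups $\SL_n(\C)$ and $\SL_n(\mathbb H)$ have the same bounded cohomology as the corresponding general linear groups, so the theorem applies to them too.

\subsection{The other classical families}
Let $G_r$ be the isometry group of the orthogonal sum of $r$ hyperbolic planes and a fixed anisotropic space over $\K$. This covers the families
\begin{gather*}
\Sp_{2r}(\R),\quad \Sp_{2r}(\C),\qquad \OO_{2r+d}(\C),\quad \mathrm{SO}^*(4r+2d)\quad(d\in\{0,1\}),\\
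\OO(r+d,r),\quad \mathrm U(r+d,r),\quad \Sp(r+d,r)\quad(d\geq0).
\end{gather*}

\begin{thmx}\label{B}
For each of these families and $r\geq1$, the restriction $\Hb^q(G_r)\to\Hb^q(G_{r-1})$ is injective for $q\leq2r-2$ and bijective for $q\leq 2r-3$.
\end{thmx}

We deduce this from a stability criterion, Theorem \ref{criterion}, which needs no transitivity hypothesis. Two points are left open: surjectivity in the borderline degree $2n-2$ of Theorem \ref{A}, and the exact range for the individual families not covered by its last sentence.

\subsection{A finiteness theorem}
The main obstacle in the proofs is that bounded cohomology has no general K\"unneth formula, because it need not be Hausdorff. The following theorem removes this obstacle.

\begin{thmx}\label{C}
The space $\Hb^q(\GL_n(\K))$ is finite-dimensional for all $n$ and $q$.
\end{thmx}

We know of no earlier result of this kind in a degree $q\geq5$, even for $n=2$. For simple Lie groups and degrees below twice the rank, the question is raised in \cite[\S1.2]{CR}.

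\subsection{Methods and earlier work}
Theorem \ref{C} is proved by passing to an ultrapower of $\K$, which is a valued field. There we use the flatmate complex of Bucher and Monod \cite{BM}. Monod \cite{Mon24} proved that it is uniformly acyclic for discrete Euclidean buildings; we need a different, equivariant argument.

For Theorem \ref{A} we assemble the chains on all $\GL_n(\K)$ into an algebra and study its generators, following Galatius, Kupers and Randal-Williams \cite{GKR}. Vanishing up to twice the rank by means of two copies of the Tits building appears in their work and, for bounded cohomology, in Monod's \cite{Mon10}. Such a vanishing line alone does not give the optimal range. We reach it by treating bounded chains as a module over compactly supported chains, whose homology is known.

\begin{rem}
Quillen's method can be pushed part of the way. Let $X(r)$ be a complex in a measurable $(\gamma,\tau)$-Quillen family \cite{DH1}. Suppose that the symmetric groups act on its simplices, compatibly with the face maps and with $G_r$, and that a transposition acts trivially on $\Hb^\bullet(G_r;L^\infty(X(r)_p))$ for $1\leq p\leq\tau(r)$. Then the alternating summand of the spectral sequence in \cite[Theorem A]{DH1} has $\mathrm E_1^{p,q}=0$ for $2\leq p\leq\tau(r)+1$; compare \cite[\S2.2]{KRS2}. Hence restriction to $G_{r-1}$ is bijective for $q\leq\min\{\gamma(r),\tau(r)-1\}$. For $\GL_n$ this stops at degree $n-1$, where transitivity runs out.
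\end{rem}

\section{Chain complexes of measures}

In this section $G$ and $H$ are locally compact second-countable groups. We use the following standard facts.
\begin{itemize}
\item For $H<G$ closed, the complexes $C_{\mathrm b}(G^{\bullet+1})^H\subset L^\infty(G^{\bullet+1})^H$ both compute $\Hb^\bullet(H)$. Dividing by a closed amenable normal subgroup does not change $\Hb^\bullet$. Both statements also hold for arbitrary discrete groups. See \cite[\S7.5, \S8.5]{Mon01}.
\item The complexes $C(G^{\bullet+1})^H\subset L^0(G^{\bullet+1})^H$ both compute $\Hc^\bullet(H)$ \cite{Moore,AM}. Here $L^0$ denotes measurable functions modulo null sets.
\item For a real reductive group, $\Hc^\bullet$ is the algebra of invariant forms on its symmetric space (van Est, see \cite{BW}). It is finite-dimensional and satisfies the K\"unneth formula.
\end{itemize}
We also use the closed range theorem, and the fact that an operator between Banach or Fr\'echet spaces whose range has finite codimension has closed range.

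\begin{con}\label{smooth}
Put $\Omega_q=G\backslash G^{q+1}$. Let $M_q(G)$ be the Banach space of finite signed Borel measures on $\Omega_q$, and $A_q(G)$ the subspace of compactly supported ones. These form chain complexes.

Fix a continuous compactly supported probability density on $G$, smooth if $G$ is a Lie group. Replacing each vertex $g_i$ by $g_ih_i$, with the $h_i$ drawn independently from this density, defines a chain map $M(G)\to L^1(\Omega_\bullet)$, called \emph{smoothing}. The prism operator $\sum_i(-1)^i(g_0,\dots,g_i,g_ih_i,\dots,g_qh_q)$ is a bounded homotopy between smoothing and the identity, and it preserves $L^1$. So $L^1(\Omega_\bullet)\subset M(G)$ is a bounded homotopy equivalence. In particular the natural map $C_{\mathrm b}(\Omega_\bullet)\to M(G)^*$ is a quasi-isomorphism.
\end{con}

\begin{lem}\label{kunneth}
If every $\Hb^q(H)$ is finite-dimensional, then the homology of $M(H)$ is dual to $\Hb^\bullet(H)$, and the shuffle product $M(H)\otimes M(G)\to M(H\times G)$ is a quasi-isomorphism. For real reductive $G$ and $H$ the same holds with $A$ and $\Hc^\bullet$.
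\end{lem}

\begin{proof}
All differentials have closed range, which gives the duality in both cases. The statement about products for $A$ then follows from the K\"unneth formula for $\Hc^\bullet$.

Let $Z\subset L^1(H^\bullet)$ be a graded space of cycles that maps isomorphically onto homology. It is finite-dimensional in each degree. Since $L^1(G^q;-)$ is an exact functor on Banach spaces, $Z\otimes L^1(G^\bullet)\to\Tot L^1(H^\bullet\times G^\bullet)$ is a quasi-isomorphism. Smoothing in both variables replaces $L^1$ by measures, and the Eilenberg--Zilber theorem finishes the proof.
\end{proof}

\section{The flatmate complex over an ultrapower}

In this section and the next, $G=\GL_n(\K)$.

\begin{set}
Fix a non-principal ultrafilter $\omega$ on $\N$ and let $F=\K^\omega$. Let $\cO\subset F$ consist of the classes of bounded sequences, and $\mathfrak m\subset\cO$ of those tending to $0$ along $\omega$. Then $\cO$ is a valuation ring with $\cO/\mathfrak m=\K$. Write $|\cdot|:F\to\Lambda\cup\{0\}$ for the associated ultrametric absolute value, where $\Lambda=F^\times/\cO^\times$ is a totally ordered abelian group. Every element of $\Lambda$ is the value of a positive element of the central subfield $\R^\omega$.

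The group $\Gamma=\GL_n(F)=G^\omega$ acts on the right vector space $V=F^n$. A basis $(e_i)$ \emph{splits} a map $x:V\to\Lambda\cup\{0\}$ if $x_i:=x(e_i)\neq0$ and $x(\sum e_ia_i)=\max x_i|a_i|$. A \emph{norm} is a map split by some basis. The norms split by a given basis form an \emph{apartment}, which the coordinates $x_i$ identify with $\Lambda^n$. Let $\Ap$ be the standard apartment and $o=(1,\dots,1)\in\Ap$. The group $\Gamma$ is transitive on norms, and the stabilizer of $o$ is $\Gamma_0=\GL_n(\cO)$.
\end{set}

A finite non-empty set $\sigma$ of norms is \emph{flat} if it lies in an apartment. A non-empty subset of an apartment is \emph{convex} if it is closed under pointwise maxima and under multiplication by $\Lambda$; both operations are computed coordinatewise. Let $\langle\sigma\rangle$ be the smallest convex set containing $\sigma$. It lies in every apartment containing $\sigma$, and an element of $\Gamma$ that fixes $\sigma$ pointwise fixes $\langle\sigma\rangle$ pointwise.

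A \emph{wall} of an apartment is a set $\{x_i=\lambda x_j\}$ with $i\neq j$. Its two closed sides are convex. A set of walls \emph{separates} $\sigma$ if two points of $\sigma$ lie strictly on opposite sides of one of these walls.

The \emph{flatmate complex} $\Fl$ is the simplicial complex of all flat sets, and $\Delta(C)$ is the full simplex on a set $C$. The $q$-simplices of a complex are understood as ordered $(q+1)$-tuples, with repetitions allowed. Chains are finite, real, augmented and carry the $\ell^1$-norm. A complex is \emph{$c$-acyclic}, for a sequence $c=(c_q)$, if each $q$-cycle $z$ bounds a chain of norm at most $c_q\|z\|$. Cones are $1$-acyclic.

\begin{lem}\label{carrier}
Let $X'\subset X$ be subcomplexes of $\Fl$. Suppose that for all $\sigma\in X$ we have $\Delta\langle\sigma\rangle\subset X$ and that $X'\cap\Delta\langle\sigma\rangle$ is $c$-acyclic. Then the chain complex of $X'$ is a deformation retract of that of $X$, by maps whose norms depend only on $c$ and the degree. The maps can be chosen equivariant under any subgroup of $\Gamma$ preserving $X$ and $X'$.
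\end{lem}

\begin{proof}
Define a retraction $\rho$ and a homotopy $h$ by induction on the degree. For $\sigma\in X'$ put $\rho\sigma=\sigma$ and $h\sigma=0$. Otherwise let $\rho\sigma$ be a controlled filling of $\rho\partial\sigma$ in $X'\cap\Delta\langle\sigma\rangle$, and let $h\sigma$ be the cone over the cycle $\sigma-\rho\sigma-h\partial\sigma$ from the first vertex of $\sigma$. The stabilizer of $\sigma$ fixes $\langle\sigma\rangle$ pointwise, so it suffices to make these choices on orbit representatives.
\end{proof}

\begin{lem}\label{pivot}
Given an apartment and a norm $z$, there is a set $\cH$ of walls, of cardinality bounded in terms of $n$, such that $\sigma\cup\{z\}$ is flat for each finite subset $\sigma$ of the apartment not separated by $\cH$. In particular, any two norms lie in a common apartment.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Let $(e_i)$ define the apartment and let $(u_k)$ split $z$. For each $i$ write $e_i=\sum u_ka_k$, choose $k$ with $z(u_k)|a_k|=z(e_i)$, and let $W_i$ be spanned by the remaining $u$'s. Comparing $u_k$-coordinates gives $z(e_ia)\leq z(e_ia+w)$ for $w\in W_i$. By the ultrametric inequality, $V=e_iF\oplus W_i$ is therefore \emph{$z$-orthogonal}, meaning that $z(e_ia+w)=\max\{z(e_ia),z(w)\}$.

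The projections of the $e_j$, $j\neq i$, to $W_i$ define an apartment of $W_i$, whose coordinates we again call $x_j$. Let $\cH$ consist of the walls $z(e_i)/x_i=z(e_j)/x_j$, together with the walls that induction provides for these $n$ apartments and the norms $z|_{W_i}$.

If $\cH$ does not separate $\sigma$, then a single index $i$ maximizes $z(e_i)/x_i$ for all $x\in\sigma$. For such $x$ we have $z\leq(z(e_i)/x_i)\,x$ on $V$. For $v=e_ia+w$ this gives
\[
x(e_ia)=\frac{x_i}{z(e_i)}\,z(e_ia)\leq\frac{x_i}{z(e_i)}\,z(v)\leq x(v).
\]
So the decomposition is also $x$-orthogonal. Hence $x|_{W_i}$ is the quotient norm on $V/e_iF$, which the projected basis splits with coordinates $x_j$. By induction some basis of $W_i$ splits $z$ and all $x\in\sigma$. Adjoin $e_i$ to it.
\end{proof}

\begin{prop}\label{flatmate}
The augmented chain complex of $\Fl$ has a $\Gamma_0$-equivariant contraction that is bounded in each degree.
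\end{prop}

\begin{proof}
For $C$ convex, let $\Delta(C;\cH)$ be the complex of finite subsets of $C$ not separated by $\cH$. For a single wall $\{x_i=\lambda x_j\}$ this is a cone. Indeed, either $C$ lies on one side, or there are $x,y\in C$ with $x_i\geq\lambda x_j$ and $y_i\leq\lambda y_j$. In the second case $\max(x,ty)$ with $t=x_i/(\lambda y_j)$ lies on the wall and is an apex. Adding one wall at a time, Lemma \ref{carrier} shows that $\Delta(C;\cH)$ is acyclic with constants depending only on $|\cH|$.

Let $\Fl_o$ consist of the $\sigma$ for which $\sigma\cup\{o\}$ is flat. Given $C$, take $\cH$ from Lemma \ref{pivot} with $z=o$. Lemma \ref{carrier} applies to $\Delta(C;\cH)\subset\Delta(C)\cap\Fl_o$, since the relevant intersections are the complexes $\Delta(\langle\sigma\rangle;\cH)$. So $\Delta(C)\cap\Fl_o$ is acyclic with constants depending only on $n$. Now Lemma \ref{carrier} applies $\Gamma_0$-equivariantly to $\Fl_o\subset\Fl$, and $\Fl_o$ is a cone with apex $o$.
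\end{proof}

\section{Finite-dimensionality}

Let $\Gamma_1$ be the kernel of $\Gamma_0\to G$ and put $Y=\Gamma/\Gamma_1$. We regard $G=\Gamma_0/\Gamma_1$ as a subset of $Y$. Write $E=\ell^\infty(Y^{\bullet+1})$ for the complex of bounded functions with the homogeneous differential.

\subsection{Cochains on the ultrapower}

\begin{prop}\label{ultra}
The restriction $E^\Gamma\to\ell^\infty(G^{\bullet+1})^G$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $T<\Gamma$ be the group of diagonal matrices with positive entries in $\R^\omega$, and let $N=T\rtimes S_n$. The group $T$ is transitive on $\Ap$.

\emph{Step 1. For $S<\Gamma_0$, the restriction $E^S\to\ell^\infty(G^{\bullet+1})^S$ is a homotopy equivalence, with bounds independent of $S$.}
By Lemma \ref{pivot}, $\Gamma=\Gamma_0T\Gamma_0$. So the $\Gamma_0$-stabilizer of a point of $Y$ is conjugate in $\Gamma_0$ to $\Gamma_0\cap t\Gamma_1t^{-1}$ for some $t\in T$. An element $g$ of this group has $g_{ij}-\delta_{ij}\in\mathfrak m$ whenever $|t_i|\leq|t_j|$. Its image in $G$ is thus unitriangular for a suitable order of the basis, so the stabilizer has amenable image. Hence there is a $\Gamma_0$-equivariant map $y\mapsto m_y$ from $Y$ to means on $G$, with $m_y=\delta_y$ for $y\in G$. Evaluate functions on tuples of means by iterated integration. Then $f\mapsto f(m_{y_0},\dots,m_{y_p})$ is a right inverse of restriction, and the prism operator $\sum_i(-1)^if(y_0,\dots,y_i,m_{y_i},\dots,m_{y_{p-1}})$ shows that it is a homotopy inverse.

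It remains to prove that $E^\Gamma\subset E^{\Gamma_0}$ is a quasi-isomorphism.

\emph{Step 2. Reduction to one apartment.}
Let $D^{p,q}=\ell^\infty(Y^{p+1}\times\Fl_q)^\Gamma$. Proposition \ref{flatmate} attaches to each norm a contraction of $\Fl$, equivariantly under $\Gamma$. The contraction attached to the image of $y_0$ shows that $E^\Gamma\to\Tot D$ is a quasi-isomorphism.

Two tuples in $\Ap^{q+1}$ that are conjugate under $\Gamma$ are conjugate under $N$. To see this, consider vector spaces with $q+1$ norms, and linear maps increasing none of them. In this additive category a one-dimensional object has the local endomorphism ring $\cO$. By the Krull--Schmidt theorem, two bases splitting the same tuple therefore give the same coordinates, up to permutation and rescaling of the basis vectors.

Consequently $D^{\bullet,q}$ is the complex of bounded $N$-equivariant maps $f:\Ap^{q+1}\to E$ with $f(\sigma)\in E^{\Gamma_\sigma}$, where $\Gamma_\sigma$ is the stabilizer of $\sigma$.

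\emph{Step 3. Reduction to Levi subgroups.}
The \emph{type} of $\sigma\in\Ap^{q+1}$ is the partition of $\{1,\dots,n\}$ in which $i$ and $j$ share a block if $x_i/x_j$ is constant on $\sigma$. Passing to a face makes the type coarser or keeps it. Let $L_\sigma$ consist of the elements of $\Gamma_\sigma$ that are block diagonal for this type. Define $D'\supset D$ by requiring only $f(\sigma)\in E^{L_\sigma}$.

Suppose that $\sigma$ starts with $o$ and has type $\pi$. Then $L_\sigma$ is the block diagonal subgroup $L_\pi$ of $\Gamma_0$, and it contains $N\cap\Gamma_\sigma$. An element of $\Gamma_0$ fixes $\sigma$ if and only if it and its inverse satisfy $|g_{ij}|\leq x_j/x_i$ for all $x\in\sigma$. So the image of $\Gamma_\sigma$ in $G$ consists of the invertible matrices supported on the preorder ``$x_i\leq x_j$ for all $x\in\sigma$''. This group is the semidirect product of the image of $L_\pi$ with a nilpotent normal subgroup.

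By Step 1, $E^{\Gamma_\sigma}\subset E^{L_\sigma}$ is therefore a quasi-isomorphism. Only finitely many preorders occur, so by Step 1 and the open mapping theorem the cones of these inclusions have primitives bounded independently of $\sigma$. Taking bounded products over $N\backslash\Ap^{q+1}$ shows that $\Tot D\to\Tot D'$ is a quasi-isomorphism.

\emph{Step 4. Evaluation at the vertex $o$ is a quasi-isomorphism $\Tot D'\to E^{\Gamma_0}$.}
Since $S_n$ is finite and lies in $\Gamma_0$, we may replace $N$-equivariance by $T$-equivariance; call the resulting double complex $D''$. For a partition $\pi$ let $T_\pi<T$ consist of the matrices constant on blocks, and let $\Ap_\pi=T_\pi o$. Write $\pi\leq\pi'$ if $\pi'$ is coarser than or equal to $\pi$, and $\top$ for the partition with one block.

For $\pi\leq\pi'$ let $S_\pi(\pi')$ be the total complex of bounded $T_{\pi'}$-equivariant maps $\Ap_{\pi'}^{\bullet+1}\to E^{L_\pi}$. Let $R_\pi(\pi')$ be the subcomplex of maps supported on tuples of type exactly $\pi'$. Filter by the number of blocks of the type, and translate the first vertex to $o$. This shows that $\Tot D''$ has graded pieces $R_\pi(\pi)$, one for each $\pi$. Likewise $S_\pi(\pi')$ has graded pieces $R_\pi(\pi'')$ with $\pi''\geq\pi'$.

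The group $T_{\pi'}$ is abelian and commutes with $L_\pi$. Coning from $to$ and averaging over $t\in T_{\pi'}$ with an invariant mean shows that the inclusion of constant maps $(E^{L_\pi})^{T_{\pi'}}\to S_\pi(\pi')$ is a quasi-isomorphism. Averaging the prism homotopies between the identity and the maps $y\mapsto ty$ shows the same for $(E^{L_\pi})^{T_{\pi'}}\subset E^{L_\pi}$. Hence evaluation at $o$ is a quasi-isomorphism $S_\pi(\pi')\to E^{L_\pi}$ for every $\pi'\geq\pi$.

It follows that the restriction $S_\pi(\pi')\to S_\pi(\top)$ has acyclic kernel. This kernel is filtered by the $R_\pi(\pi'')$ with $\pi'\leq\pi''<\top$. By downward induction on $\pi'$, each $R_\pi(\pi')$ with $\pi'\neq\top$ is acyclic. So $\Tot D''\to S_\top(\top)\to E^{\Gamma_0}$ are quasi-isomorphisms.

The composite $E^\Gamma\to\Tot D\to\Tot D'\to E^{\Gamma_0}$ is the inclusion, which proves the proposition.
\end{proof}

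\subsection{Returning to the Lie group}
Give $G$ the proper left-invariant metric
\[
d(g,h)=\log(1+\|g^{-1}h-1\|)+\log(1+\|h^{-1}g-1\|),
\]
and give $\Omega_p$ the quotient of the maximum metric. A sequence in $\Omega_p$ defines a point of $\Gamma\backslash Y^{p+1}$. Two sequences define the same point if and only if their distance tends to $0$ along $\omega$. The point lies in $\Omega_p$ if and only if the sequence is bounded along $\omega$. All limits in $k$ below are taken along $\omega$.

Put $Q_p=\ell^1(\Gamma\backslash Y^{p+1})/\ell^1(\Omega_p)$. By Proposition \ref{ultra} the dual complex is exact, so $Q$ is exact. By the open mapping theorem there are constants $c_p>0$ such that for each $z\in Q_p$ there is $w\in Q_{p+1}$ with
\begin{equation}\label{fill}
\|w\|\leq c_p\|z\|,\qquad\|z-\partial w\|\leq c_p\|\partial z\|.
\end{equation}

For a finite chain $z$ on $\Omega_p$ let $\nu_{j,l}(z)$ be the supremum of $f(z)$ over all $l$-Lipschitz functions $f:\Omega_p\to[-1,1]$ that vanish on the ball of radius $j$ about the base point. These seminorms are at most $\|z\|_1$, decrease in $j$ and increase in $l$.

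A sequence of chains $z_k$ with bounded norm and boundedly many terms has a limit $z\in Q_p$. Grouping the terms whose mutual distance tends to $0$ gives
\begin{equation}\label{limit}
\|z\|=\inf_j\sup_l\lim_k\nu_{j,l}(z_k).
\end{equation}

\begin{lem}\label{transfer}
For each $p$ there is a constant $C_p$ with the following property. Let $\varepsilon>0$ and let $(\mu_k)$ be Borel probability measures on $\Omega_p$. Then there are $m\in\N$ and Borel maps $h_k$, sending each $\sigma\in\Omega_{p-1}\sqcup\Omega_p$ to a chain of the next degree with at most $m$ terms and norm at most $C_p$, such that $u_k(\sigma)=\sigma-\partial h_k\sigma-h_k\partial\sigma$ satisfies
\[
\inf_j\sup_l\lim_k\int\nu_{j,l}(u_k(\sigma))\,d\mu_k(\sigma)\leq\varepsilon.
\]
\end{lem}

\begin{proof}
For $p=0$ take $h_k=0$, since $\Omega_0$ is a point. For $p\geq1$, apply the case $p-1$ to the average of the $p+1$ face push-forwards of $\mu_k$ and to $\varepsilon'=\varepsilon/(2c_p(p+1))$. This defines $h_k$ on $\Omega_{p-1}$. For $\sigma\in\Omega_p$ put $z_k(\sigma)=\sigma-h_k\partial\sigma$, so that $\partial z_k(\sigma)=u_k(\partial\sigma)$. Choose $C_p>C_{p-1}+c_p(1+(p+1)C_{p-1})$ and set
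\[
b_k^{j,l}(\sigma)=\nu_{j,l}(\partial z_k(\sigma)),\qquad a_k^{j,l}(\sigma)=\inf_w\nu_{j,l}(z_k(\sigma)-\partial w),
\]
where $w$ runs over chains with at most $j$ terms and norm at most $C_p$. A countable dense set of $w$ suffices, so these functions are Borel. They are uniformly bounded, decrease in $j$ and increase in $l$. By induction, $\inf_j\sup_l\lim_k\int b_k^{j,l}\,d\mu_k\leq(p+1)\varepsilon'$.

Let $(\sigma_k)$ be any sequence in $\Omega_p$. Apply \eqref{fill} to the limit of $z_k(\sigma_k)$, approximate $w$ by a finite chain, and represent that by a sequence of chains. By \eqref{limit} we get
\begin{equation}\label{pointwise}
\inf_j\sup_l\lim_ka_k^{j,l}(\sigma_k)\leq c_p\inf_j\sup_l\lim_kb_k^{j,l}(\sigma_k).
\end{equation}

To integrate this inequality, consider the joint law of all the $a_k^{j,l}$ and $b_k^{j,l}$ under $\mu_k$. It is a probability measure on a fixed compact metrizable cube; let $\lambda$ be the weak limit of these laws. By a diagonal argument, each point of the support of $\lambda$ is the limit of the values at some sequence $(\sigma_k)$. So \eqref{pointwise} holds for the coordinate functions $\lambda$-almost everywhere. Monotone convergence gives
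\[
\inf_j\sup_l\lim_k\int a_k^{j,l}\,d\mu_k\leq c_p(p+1)\varepsilon'<\varepsilon.
\]

Fix $j$ for which the supremum is less than $\varepsilon$. Choose $l(k)\to\infty$ so slowly that $\lim_k\int a_k^{j,l(k)}d\mu_k\leq\varepsilon$. Let $h_k\sigma$ be the first $w$ in the countable set that attains $a_k^{j,l(k)}(\sigma)$ up to $1/k$. Since $\nu_{j,l}\leq\nu_{j,l(k)}$ for $l\leq l(k)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $Z^q\subset L^\infty(\Omega_q)$ be the space of cocycles, and $\overline B{}^q\subset Z^q$ the weak-$*$ closure of the coboundaries. We claim:
\begin{itemize}
\item[$(*)$] If $(f_k)$ is bounded in $L^\infty(\Omega_q)$ and $\|\delta f_k\|\to0$, then there is $f\in Z^q$ with $\operatorname{dist}(f_k-f,\overline B{}^q)\to0$.
\end{itemize}
The adjoint of smoothing changes $f_k$ by a coboundary and an error $O(\|\delta f_k\|)$. So we may assume that the $f_k$ are uniformly Lipschitz. They then converge locally uniformly to a cocycle $f$. After subtracting $f$ and rescaling, we may assume $f=0$ and $\|f_k\|\leq1$.

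By duality it suffices to show that $f_k(z_k)\to0$ for any cycles $z_k\in L^1(\Omega_q)$ of norm one. Apply Lemma \ref{transfer} to $\mu_k=|z_k|$. Since $\partial z_k=0$, the term $h_k\partial\sigma$ integrates to zero against $z_k$, and so
\[
|f_k(z_k)|\leq\int|f_k(u_k(\sigma))|\,d\mu_k(\sigma)+C_q\|\delta f_k\|.
\]
Let $l$ be a common Lipschitz constant. For each $j$, truncation shows that $f_k$ is uniformly within $o(1)$ of a test function for $\nu_{j,l}$. Therefore $\lim_k|f_k(z_k)|\leq\varepsilon$. As $\varepsilon$ is arbitrary, $(*)$ follows.

If $\delta$ did not have closed range on $L^\infty(\Omega_q)$, there would be a bounded sequence with $\operatorname{dist}(f_k,Z^q)=1$ and $\|\delta f_k\|\to0$, contradicting $(*)$. So all ranges are closed. They are then weak-$*$ closed, because $\delta$ is an adjoint. Hence $\Hb^q(G)=Z^q/\overline B{}^q$ is a Banach space, and by $(*)$ each bounded sequence in it has a convergent subsequence. It is therefore finite-dimensional.
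\end{proof}

\section{Cubes of Levi subgroups}

Let $G$ be $\GL_n(\K)$ or one of the groups $G_r$ of Theorem \ref{B}. Put $\ell=n-1$ or $\ell=r$, respectively, and let $S$ be the set of the $\ell$ possible dimensions of non-zero proper, respectively non-zero isotropic, subspaces. For $I\subset S$ let $P_I$ be the stabilizer of the standard flag with dimensions $S\setminus I$. Let $\bar P_I$ be its opposite and $L_I=P_I\cap\bar P_I$. Thus $L_I$ has the form
\[
\GL_{a_1}(\K)\times\dots\times\GL_{a_k}(\K)\quad\text{or}\quad\GL_{a_1}(\K)\times\dots\times\GL_{a_k}(\K)\times G_b .
\]
Restriction makes the bounded continuous cochains on the $L_I$ into a cube of complexes. Let $\cK_{\mathrm b}$ be its total complex, with $L_I$ placed in degree $|S\setminus I|$. Define $\cK_{\mathrm c}$ in the same way from continuous cochains, and $\cK^M$, $\cK^A$ from the chain complexes $M(L_I)$, $A(L_I)$.

\begin{prop}\label{levi}
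Suppose that $G$ is not $\OO(1,1)$ or $\OO_2(\C)$. Then $\HH^q(\cK_{\mathrm b})=\HH^q(\cK_{\mathrm c})=0$ for $q<2\ell$, and $\HH^{2\ell}(\cK_{\mathrm b})\to\HH^{2\ell}(\cK_{\mathrm c})$ is injective.
\end{prop}

\begin{proof}
We first exclude $\OO(r,r)$ and $\OO_{2r}(\C)$. Then $S$ is the set of simple restricted roots and the flags form the Tits building of $G$. Steps 1--3 use only this structure, and so they apply to the real points of any connected reductive group as well. The letter $L$ without a subscript stands for either $L^\infty$ or $L^0$.

\emph{Step 1. A measurable Solomon--Tits contraction.}
Let $c_0$ be the chamber fixed by $P_\emptyset$, and $\bar\sigma_I$ the simplex with stabilizer $\bar P_I$. For $I\neq\emptyset$ let $\Sigma_I$ be the intersection of the half-apartments $\{\alpha\geq0\}$, $\alpha\in I$, in the standard apartment. It is contractible, contains $\bar\sigma_I$, decreases as $I$ grows, and is fixed pointwise by $P_\emptyset\cap\bar P_I$. Starting with the empty simplex $\bar\sigma_S$, we can thus choose chains $h(\bar\sigma_I)$ in $\Sigma_I$ with $\partial h(\bar\sigma_I)=\bar\sigma_I-h(\partial\bar\sigma_I)$.

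Put $h_{gc_0}(g\bar\sigma_I)=g\,h(\bar\sigma_I)$. The orbit of $(c_0,\bar\sigma_I)$ is conull, so this defines $h_c(\sigma)$ for almost every chamber $c$ and almost every simplex $\sigma$ that is not a chamber. We have $\partial h_c+h_c\partial=1$ on such simplices. Each simplex in $h_c(\sigma)$ depends equivariantly on $(c,\sigma)$, hence in a way that preserves measure classes. So $h$ acts on $L^\infty$ and $L^0$ cochains, at the cost of an extra variable $c$.

Let $W$ be a standard measure space, and consider the total complex of
\[
(I,J)\longmapsto L(W\times G/P_I\times G/\bar P_J).
\]
Apply the contraction to the first factor, and to the second factor where the first is in top degree. This gives a homotopy $\eta$, depending on two chambers, with $\delta\eta+\eta\delta=1$ in degrees below $2\ell$. For a given cochain, Fubini's theorem lets us fix the two chambers. So the complex is exact below its top degree $2\ell$. Moreover, if a bounded $f$ of top degree equals $\delta\varphi$ with $\varphi\in L^0$, then $f=\delta\eta f$ with $\eta f$ bounded. Hence the top cohomology for $L^\infty$ injects into that for $L^0$.

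\emph{Step 2. A triple complex.}
Let $\mathcal E$ be the total complex of
\[
L(G^{p+1}\times G/P_I\times G/\bar P_J)^G\cong L(G^p\times G/P_I\times G/\bar P_J).
\]
By Step 1, $\HH^q(\mathcal E)=0$ for $q<2\ell$, and $\HH^{2\ell}(\mathcal E)$ embeds into the top cohomology for $p=0$. So the assertions of the proposition hold for $\mathcal E$.

\emph{Step 3. Comparison with the cube.}
The group $G$ has a conull orbit on $G/P_I\times G/\bar P_J$, with stabilizer $P_I\cap\bar P_J=L_{I\cap J}\ltimes U$ and $U$ unipotent. So the $p$-direction computes the cohomology of this stabilizer. Restriction to $L_{I\cap J}$ is an isomorphism on $\Hb^\bullet$, since $U$ is amenable.

It is also an isomorphism on $\Hc^\bullet$. Indeed, choose $a$ in the split centre of $L_{I\cap J}$ with $\alpha(a)>1$ for $\alpha\in J\setminus I$ and $\alpha(a)<1$ for $\alpha\in I\setminus J$. All eigenvalues of $a$ on the Lie algebra of $U$ exceed $1$. So $a$ has no eigenvalue $1$ on $\Hc^k(U)$ for $k>0$, and the Hochschild--Serre spectral sequence collapses.

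If $J\neq S$, pick $\alpha\notin J$. The set $I\cap J$ does not depend on whether $\alpha\in I$, so the part of $\mathcal E$ with this $J$ is acyclic. Therefore $\mathcal E$ is quasi-isomorphic to its quotient $J=S$, which is $\Tot_IL(G^{\bullet+1})^{P_I}$. The quasi-isomorphisms
\[
L(G^{\bullet+1})^{P_I}\longleftarrow C(G^{\bullet+1})^{P_I}\longrightarrow C(L_I^{\bullet+1})^{L_I},
\]
with $C_{\mathrm b}$ in place of $C$ in the bounded case, identify this quotient with $\cK_{\mathrm c}$ or $\cK_{\mathrm b}$.

\emph{Step 4. The remaining groups.}
Let $G=\OO(r,r)$ or $\OO_{2r}(\C)$ with $r\geq2$, and let $G^+$ be the subgroup of determinant one. As in Step 3, the cube of $G$ is quasi-isomorphic to $\Tot_IL(G^{\bullet+1}\times G/P_I)^G$. This is a direct summand of the corresponding complex of $G^+$-invariants. The complex of isotropic flags arises from the building of $G^+$, of type $D_r$, by subdividing the edges that join two maximal isotropic subspaces. Summing over the two halves of each subdivided simplex is a $G^+$-equivariant homotopy equivalence of the $L^\infty$ and $L^0$ cochain complexes. So the assertions for $G$ follow from those for $G^+$.
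\end{proof}

\begin{cor}\label{levichains}
In all cases $\HH_q(\cK^M)=0$ for $q<2\ell$. For $G=\GL_n(\K)$ the same holds for $\cK^A$, and $\HH_{2\ell}(\cK^A)\to\HH_{2\ell}(\cK^M)$ is surjective.
\end{cor}

\begin{proof}
For $\OO(1,1)$ and $\OO_2(\C)$ both groups in the cube are amenable, so $\cK^M$ is acyclic. Otherwise $\HH^{2\ell}(\cK_{\mathrm b})$ is finite-dimensional, because $\HH^{2\ell}(\cK_{\mathrm c})$ is. Thus the dual of $\cK^M$ is exact below degree $2\ell$, and its differential into degree $2\ell$ has closed range. This gives the first claim. For $\GL_n(\K)$ all the homology groups are finite-dimensional, by Theorem \ref{C} and Lemma \ref{kunneth}, and the remaining claims are dual to Proposition \ref{levi}.
\end{proof}

\section{Proof of the main theorems}

\subsection{General linear groups}
Block sum and the shuffle product make
\[
\bA=\R\oplus\bigoplus_{n\geq1}A(\GL_n(\K))\ \subset\ \bM=\R\oplus\bigoplus_{n\geq1}M(\GL_n(\K))
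\]
into differential graded algebras. They are bigraded by the \emph{rank} $n$ and the degree $q$, and a subscript $(n,q)$ refers to this bigrading. Let $\iota$ be the point mass in bidegree $(1,0)$. Multiplication by $\iota$ is the stabilization map; denote its mapping cones by $\bA/\iota$ and $\bM/\iota$.

By van Est's theorem, $\Hc^\bullet(\GL_n(\K))$ is an exterior algebra. Its generators have degrees $1,3,\dots,2n-1$ for $\C$, the degrees $1,5,9,\dots$ not exceeding $2n-1$ for $\R$, and degrees $1,5,\dots,4n-3$ for $\mathbb H$. Restriction to $\GL_{n-1}(\K)$ is surjective, with kernel in degrees at least $2n-1$. Hence
\begin{equation}\label{vanEst}
\HH_{n,q}(\bA/\iota)=0\qquad\text{for }q<2n-1.
\end{equation}

\begin{prop}\label{connectivity}
$\HH_{n,q}(\bM/\iota)=0$ for $q<2n-1$.
\end{prop}

\begin{proof}
By Theorem \ref{C} and Lemma \ref{kunneth}, the shuffle product maps the rank $n$ part of the bar construction of $\bM$ quasi-isomorphically to the cube $\cK^M$ of $\GL_n(\K)$, shifted up by one. The same holds for $\bA$. By Corollary \ref{levichains},
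\begin{equation}\label{tor}
\begin{gathered}
\Tor^{\bA}_{n,q}(\R,\R)=\Tor^{\bM}_{n,q}(\R,\R)=0\quad\text{for }q<2n-1,\\
\Tor^{\bA}_{n,2n-1}(\R,\R)\to\Tor^{\bM}_{n,2n-1}(\R,\R)\quad\text{is surjective}.
\end{gathered}
\end{equation}

In each rank $n$, pass to coinvariants under conjugation by the permutation matrices $S_n$. This does not change homology, because $S_n$ is finite and conjugation acts trivially on homology. It makes both algebras strictly graded-commutative. For the rest of this proof $\bA$ and $\bM$ denote these quotients.

We use the theory of minimal models in characteristic zero \cite{Quillen,FHT}; here the models are built by induction on the rank. Such an algebra $\mathbf R$ has a minimal model $\Sym(V_{\mathbf R})$, where $\Sym$ is the free graded-commutative algebra. There is an isomorphism of algebras $\Tor^{\mathbf R}(\R,\R)\cong\Sym(V_{\mathbf R}[1])$, and the space of indecomposables is naturally $V_{\mathbf R}[1]$. The map $\bA\to\bM$ has a minimal relative model $\bA\otimes\Sym(W)\xrightarrow{\ \simeq\ }\bM$, and there are exact sequences
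\begin{equation}\label{transitivity}
(V_\bA)_{n,q}\to(V_\bM)_{n,q}\to W_{n,q}\to(V_\bA)_{n,q-1}\to(V_\bM)_{n,q-1}.
\end{equation}

For $\mathbf R\in\{\bA,\bM\}$ the class $\iota$ is a generator. It gives an exterior generator $s$ of $\Tor^{\mathbf R}(\R,\R)$ in bidegree $(1,1)$. Put $\Theta^{\mathbf R}=\Tor^{\mathbf R}(\R,\R)/(s)$. Multiplication by $s$ gives short exact sequences
\[
0\to\Theta^{\mathbf R}_{n,q}\to\Tor^{\mathbf R}_{n+1,q+1}(\R,\R)\to\Theta^{\mathbf R}_{n+1,q+1}\to0.
\]
By \eqref{tor}, $\Theta^{\mathbf R}_{n,q}=0$ for $q<2n$. Consequently $\Theta^{\mathbf R}_{n,2n}\cong\Tor^{\mathbf R}_{n+1,2n+1}(\R,\R)$, and so $\Theta^{\bA}_{n,2n}\to\Theta^{\bM}_{n,2n}$ is surjective.

The indecomposables of $\Theta^{\mathbf R}$ are $(V_{\mathbf R}/\R\iota)[1]$. Thus $V_\bA/\R\iota$ and $V_\bM/\R\iota$ vanish for $q<2n-1$, and $V_\bA\to V_\bM$ is surjective for $q=2n-1$. By \eqref{transitivity},
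\[
W_{n,q}=0\qquad\text{for }q<2n.
\]

Now $\bM/\iota\simeq(\bA/\iota)\otimes\Sym(W)$. Filter the right side by the rank of the second factor. In total rank $n$, each graded piece is the tensor product of the rank $a$ part of $\bA/\iota$ with a complex concentrated in degrees at least $2(n-a)$. By \eqref{vanEst} it has no homology below degree $2n-1$.
\end{proof}

A complex of Banach spaces that is exact below some degree has a dual that is exact below the same degree. So Proposition \ref{connectivity} and the long exact sequence of the mapping cone prove the first assertion of Theorem \ref{A}.

\subsection{A stability criterion}

\begin{thm}\label{criterion}
Let $(G_r)_{r\geq0}$ be locally compact second-countable groups with continuous homomorphisms $\GL_a(\K)\times G_b\to G_{a+b}$, $a\geq1$, that are associative with respect to block sum. Consider the cube with entries
\[
M(\GL_{a_1}(\K)\times\dots\times\GL_{a_k}(\K)\times G_b),\qquad a_1+\dots+a_k+b=r,
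\]
placed in degree $k$. Suppose that for each $r$ its total complex has no homology below degree $\kappa(r)$, and put
\[
m(r)=\min\Big\{\kappa(r),\ \min_{0\leq b<r}\big(\kappa(b)+2(r-b)-1\big)\Big\}.
\]
Then $\Hb^q(G_r)\to\Hb^q(G_{r-1})$ is injective for $q<m(r)$ and bijective for $q<m(r)-1$.
\end{thm}

\begin{proof}
The sum $\mathcal M=\bigoplus_rM(G_r)$ is a left $\bM$-module. The mapping cone of stabilization on it is $(\bM/\iota)\otimes_\bM\mathcal M$, which is quasi-isomorphic to the bar construction $B(\bM/\iota,\bM,\mathcal M)$. Filter the latter by the rank of the first factor. In total rank $r$ the graded pieces are
\[
(\bM/\iota)_{r-b}\otimes B(\R,\bM,\mathcal M)_b,\qquad0\leq b\leq r.
\]
By Theorem \ref{C} and Lemma \ref{kunneth}, the second factor is quasi-isomorphic to the total complex of the cube for $G_b$. The first factor is $\R$ if $b=r$. Otherwise, by Proposition \ref{connectivity}, it has no homology below degree $2(r-b)-1$. So the cone is exact below degree $m(r)$, and we dualize as before.
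\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Corollary \ref{levichains} we may take $\kappa(r)=2r$. Then $m(r)=2r-1$.
\end{proof}

\subsection{Sharpness}
It remains to prove the last assertion of Theorem \ref{A}. We use Goncharov's cocycle for the Borel class \cite{Gon}. That this class is bounded is a case of the theorem of \cite{KRS1}. We also need a bounded representative that restricts to zero, so we give a direct argument. The area estimate in it is the one known for amoebas \cite{Mik}.

Let $n\geq2$ and $m=2n-1$. For smooth functions on $\mathbb P=\mathbb P^{n-1}(\C)$ put
\[
\mathcal I(u_1,\dots,u_m)=\int_{\mathbb P}u_1\,du_2\wedge\dots\wedge du_m.
\]
By Stokes' theorem $\mathcal I$ is alternating. For positive definite Hermitian forms $H_0,\dots,H_m$ on $\C^n$ let
\[
\psi(H_0,\dots,H_m)=\mathcal I(u_1,\dots,u_m),\qquad u_i=\log(H_i/H_0).
\]
This function is smooth and $\GL_n(\C)$-invariant. It is a cocycle, because for any fixed form $H_*$ it is the coboundary of the function $\mathcal I(\log(H_1/H_*),\dots,\log(H_m/H_*))$.

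\emph{The cocycle is bounded.} Up to sign, $\psi$ is the integral over $\R^m$ of the winding number $w$ of the map $u=(u_1,\dots,u_m):\mathbb P\to\R^m$. Since $w$ is integer-valued and its total variation is at most the area of $u$, the Sobolev inequality gives
\[
|\psi|\leq\int|w|^{m/(m-1)}\leq C\cdot\operatorname{Area}(u)^{m/(m-1)}.
\]
Write $H_i=\sum_a|f_{ia}|^2$ with linear forms $f_{ia}$. At almost every point, $du_i$ is a convex combination of the forms $d\log|f_{ia}/f_{0b}|^2$. So the area is bounded by a fixed multiple of a sum of boundedly many integrals
\[
\int_{\mathbb P}\big|\,d\log|\varphi_1|\wedge\dots\wedge d\log|\varphi_{2n-2}|\,\big|=\int_{\mathbb P}\big|\,d\arg\varphi_1\wedge\dots\wedge d\arg\varphi_{2n-2}\,\big|,
\]
where each $\varphi_j$ is a quotient of linear forms. The equality follows from the Cauchy--Riemann equations. Prescribing $\arg\varphi_j$ imposes a real quadratic equation in an affine chart. By B\'ezout's theorem and the area formula, each integral is at most $(4\pi)^{2n-2}$.

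\emph{Its class is non-zero.} At the standard form $|z|^2$, the van Est form of $\psi$ is a non-zero multiple of
\[
(X_1,\dots,X_m)\longmapsto\mathcal I(X_1/|z|^2,\dots,X_m/|z|^2),
\]
where the $X_i$ are Hermitian forms. Take for the $X_i$ the form $|z_1|^2$ and the real and imaginary parts of $z_1\bar z_j$, $2\leq j\leq n$. The resulting map $\mathbb P\to\R^m$ is an inverse stereographic projection from the chart $\{z_1\neq0\}$ onto a round sphere minus a point. So $\mathcal I$ is, up to sign, the volume of a ball. Hence $[\psi]\neq0$ in $\Hc^m(\GL_n(\C))$.

\emph{It restricts to zero.} The forms in the $\GL_{n-1}(\C)$-orbit of $|z|^2$ are invariant under rotation of the remaining coordinate. For such forms all the $du_i$ annihilate a vector field that is non-zero almost everywhere. So the integrand vanishes, and $\psi$ restricts to the zero cochain.

This settles the case $\K=\C$. It also shows that the image of $[\psi]$ in $\Hc^{2n-1}(\GL_n(\C))$ is a non-zero multiple of the top generator. For odd $n$ that generator restricts to the top generator for $\GL_n(\R)$. So the restriction of $\psi$ to $\GL_n(\R)$ is a non-zero bounded class that vanishes on $\GL_{n-1}(\R)$. This completes the proof of Theorem \ref{A}. \qed

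\end{document}
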